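\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\Sph{{\mathbb S}}
\newcommand\p{\partial}
\newcommand\cR{{\mathcal R}}
\newcommand\cD{{\mathcal D}}
\newcommand\cF{{\mathcal F}}
\newcommand\cN{{\mathcal N}}
\newcommand\cE{{\mathcal E}}
\newcommand\fa{{\mathfrak a}}
\newcommand\vt{\vartheta}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Non-uniqueness of Schr\"odinger maps in $C^{1-\varepsilon}(\R^d)$
and $H^{d/2-\varepsilon}(\R^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Schr\"odinger maps from $\R^d$, $d\ge2$, to the sphere are not
determined by their initial data in $C^\alpha$ for any $\alpha<1$, nor in $H^s$
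for any $s<d/2$. The solutions are smooth for positive time. If $d\ge3$ they can
be taken with finite and conserved energy, and then the H\"older range is sharp.
\end{abstract}

\section{Introduction}

The critical points of the Dirichlet integral for maps into the unit sphere are
the harmonic maps. The same functional generates the harmonic map heat flow and
the wave map equation. For both, weak solutions in three space dimensions can
fail to be unique, by the work of Coron \cite{Coron} and Widmayer \cite{Wid}.
Alouges and Soyeur \cite{AS} proved the same for the damped Landau--Lifshitz
equation. These examples start from discontinuous harmonic maps.

The Hamiltonian flow of the Dirichlet integral is the Schr\"odinger map equation
\begin{equation}\label{smu}
 \p_t u=u\times\Delta u,\qquad u:[0,T]\times\R^d\to\Sph^2,
\end{equation}
which describes a ferromagnet without damping. We use the stereographic
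coordinate $z$, so that $u=(2\Re z,2\Im z,1-|z|^2)/(1+|z|^2)$ and $z=0$ is the
north pole $\mathbf n$. Then \eqref{smu} becomes
\begin{equation}\label{sm}
 \cR(z):=i\p_tz+\Delta z-\Gamma(z)(\nabla z)^2=0,\qquad
 \Gamma(z)=\frac{2\bar z}{1+|z|^2},
\end{equation}
where $v^2=\sum_j v_j^2$ for a complex vector $v$. Smooth decaying solutions
conserve the mass and the energy,
\[
 \int\frac{|z|^2}{1+|z|^2}\,dx,\qquad \frac12\int\frac{|\nabla z|^2}{(1+|z|^2)^2}\,dx .
\]
The norms of $\dot H^{d/2}$ and of $L^\infty$ are invariant under scaling.

Sulem, Sulem and Bardos \cite{SSB} constructed local smooth solutions and global
weak solutions. How much regularity is needed for uniqueness has been studied
since then. For the planar system in the Coulomb gauge of Nahmod, Stefanov and
Uhlenbeck \cite{NSU}, Kato \cite{Kato} proved uniqueness at the level
$z\in H^2$. Kato and Koch \cite{KK} reached $H^{7/4+\varepsilon}$ by estimating
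differences in a weak norm. For the maps themselves, McGahagan \cite{McG} and
Song and Wang \cite{SW} proved uniqueness of Lipschitz solutions with some control
of second derivatives, and Shimizu \cite{Shi} treated $H^2(\R^2)$. Bejenaru,
Ionescu, Kenig and Tataru \cite{BIKT} proved global well-posedness for small
data in $\dot H^{d/2}$.

This paper determines where uniqueness ends on the H\"older scale, and shows
that on the Sobolev scale it fails everywhere below the scaling exponent. Our
main result is the following.

\begin{theorem}\label{main}
Let $d\ge2$, $0<\alpha<1$ and
\[
 0\le s<1+(1-\alpha)\Bigl(\frac d2-1\Bigr).
\]
Let $z^*\in C([0,T];H^\infty)$ be a solution of \eqref{sm} whose initial datum is
compactly supported and not zero. Then every neighborhood of $z^*$ in
$C([0,T];H^s\cap C^\alpha)$ contains two solutions $z^0$, $z^1$ with the
following properties.
\begin{enumerate}
\item[(a)] $z^0(0)=z^1(0)\in C^\infty(\R^d)$, but $z^0(T)\ne z^1(T)$.
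\item[(b)] Both are smooth on $(0,T]\times\R^d$, and their gradients lie in
$L^p(0,T;L^\infty)$ for every $p<2$.
\item[(c)] Both are limits in $C([0,T];H^s\cap C^\alpha)$ of $H^\infty$ solutions
with compactly supported data. In particular they conserve the mass, and also
the energy if $s\ge1$.
\end{enumerate}
\end{theorem}

If $d\ge3$ we may take $s=1$ and any $\alpha<1$. On the other hand, solutions with
$u-\mathbf n\in L^\infty H^1$ and $\nabla u\in L^2L^\infty$ are unique, by the
energy method (Lemma \ref{l2} below). So for finite energy solutions in
dimensions $d\ge3$ both the H\"older exponent $1$ and the time exponent $2$ are
sharp. Uniqueness thus fails in spaces which are almost a full derivative above
scaling. Neither conservation of energy nor approximation by smooth solutions
restores it. Taking $\alpha$ small gives non-uniqueness in $C([0,T];H^s)$ for
every $s<d/2$ and $d\ge2$.

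\begin{remark}
The datum is smooth, but its gradient is unbounded near spatial infinity, and
the proof uses the unbounded domain. For $d=2$ the theorem requires $s<1$. It
says nothing about planar solutions of finite energy, or about the global
regularity problem for large data.
\end{remark}

The datum is a sum of wave packets with rapidly increasing frequencies
$\lambda_n$. Each packet is modulationally unstable for a short time, and then
disperses. During that time it turns a tiny transversal shear into fringes of
its intensity. When the packet later crosses the slower packets, it displaces
them by an amount proportional to its intensity, and so the fringes produce a new
shear. We choose the time of the crossing so that this shear has the most
unstable wave number of the next slower packet. A perturbation can therefore
descend from infinite frequency in finite time. The main difficulty is that all
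errors are amplified too. We control them with an $L^2$ estimate for differences
whose constant is exactly the maximal rate of the instability.

The picture of errors descending through infinitely many scales goes back to
Lorenz \cite{Lor}. For fluids, Vishik \cite{Vis} and Albritton, Bru\'e and Colombo
\cite{ABC} derived non-uniqueness from a self-similar instability, with a force.
Coiculescu and Palasek \cite{CP} and Cheskidov, Dai and Palasek \cite{CDP}
obtained it from inverse cascades, with solutions that are smooth for positive
time. The sharpness of $L^2L^\infty$ for the Navier--Stokes equations is due to
Cheskidov and Luo \cite{CL}. The instability used here is that of Benjamin and
Feir \cite{BF}. We follow Grenier \cite{Gre} in beating exponential losses by
approximate solutions of high order; see Carles \cite{Car} for related
constructions for Schr\"odinger equations.

Notation: $\|\cdot\|_p$ is the norm of $L^p(\R^d)$, $H^\infty=\bigcap_kH^k$, and
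$e_1$ is the first basis vector of $\R^d$. We set
\[
 \Lambda(z;t',t)=2\int_{t'}^t\|\nabla z\|_\infty^2\,dt'' .
\]
Repeated spatial indices are summed.

\section{Preliminary results}

We use the classical local theory \cite{SSB,DW,McG}. For data with
$u_0-\mathbf n\in H^\infty$ there is a unique solution of \eqref{smu} with
$u-\mathbf n\in C([0,T_0];H^\infty)$, where $T_0$ depends only on the $H^{k_0}$
norm of $u_0-\mathbf n$ for some $k_0=k_0(d)$. Hence an $H^\infty$ solution of
\eqref{sm} continues as long as its Sobolev norms stay bounded.

With $x_0=t$ and $0\le j\le d$ put
\[
 \psi_j=\frac{\p_jz}{1+|z|^2},\qquad D_j=\p_j-2i\Im(\bar z\psi_j),\qquad
 \Delta_D=\sum_{j=1}^dD_j^2 .
\]
As in \cite{NSU} and \cite[Appendix]{KK}, solutions satisfy
\[
 \psi_0=iD_j\psi_j,\qquad D_j\psi_k=D_k\psi_j,\qquad
 [D_j,D_k]=iF_{jk},\quad F_{jk}=-4\Im(\bar\psi_j\psi_k),
\]
and therefore
\begin{equation}\label{mse}
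 (D_0-i\Delta_D)\psi_j=-F_{jk}\psi_k .
\end{equation}

Our approximate solutions depend on a large parameter $\lambda$. Once we have
fixed a number $\rho$, called the \emph{cost} of a derivative, we write $X=O(A)$
if $|\p^\gamma X|\le C_\gamma A\rho^{|\gamma|}$ for all $\gamma$, with $C_\gamma$
independent of $\lambda$. We solve equations by the following device.

\begin{lemma}\label{picard}
Let $\mathcal P$ be a linear operator, and let $\mathcal SF$ be the solution of
$\mathcal PX=F$ with given side conditions. Suppose that $\mathcal S\cN$ maps a
class of the form $X_0+O(A)$ into itself, with $A\le\lambda^C$. Suppose also that,
for some $c>0$ and all $X$, $X'$ in this class with $X-X'=O(A')$,
\[
 \mathcal S\cN(X)-\mathcal S\cN(X')=O(\lambda^{-c}A'),\qquad
 \cN(X)-\cN(X')=O(\lambda^CA').
\]
Then for every $M$ there is an $X$ in the class which satisfies the side
conditions and $\mathcal PX=\cN(X)+O(\lambda^{-M})$.
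\end{lemma}

\begin{proof}
The iterates $X_{j+1}=\mathcal S\cN(X_j)$ satisfy
$X_{j+1}-X_j=O(\lambda^{-cj}A)$ and
$\mathcal PX_{j+1}-\cN(X_{j+1})=\cN(X_j)-\cN(X_{j+1})$. Take $j$ large.
\end{proof}

The operator $\cN$ may lose derivatives, since only finitely many iterations
are made. We call an error \emph{negligible} if it can be made smaller than
$\lambda^{-M}$ for any prescribed $M$.

\section{The energy estimates}

We begin with the estimate for differences. The value of its constant is
essential.

\begin{lemma}\label{l2}
Let $u$ and $U$ be maps into $\Sph^2$ with $u-\mathbf n$,
$U-\mathbf n\in L^\infty H^1$ and $\nabla u$, $\nabla U\in L^2L^\infty$. Suppose
that $u$ is a weak solution of \eqref{smu} and that $\p_tU=U\times\Delta U+R$
with $R\in L^1L^2$. Then
\[
 \frac d{dt}\|u-U\|_2\le
 \Bigl\|\frac{|\nabla u|^2+|\nabla U|^2}{2\max\{|u+U|,1\}}\Bigr\|_\infty\|u-U\|_2+\|R\|_2 .
\]
\end{lemma}

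\begin{proof}
Let $w=u-U$ and $v=(u+U)/2$. Then
$\p_tw=\p_j(v\times\p_jw+w\times\p_jv)-R$, and so
\[
 \frac12\frac d{dt}\|w\|_2^2=-\int\det(w,\p_jv,\p_jw)\,dx-\int w\cdot R\,dx .
\]
We have $v\cdot w=0$ and $|v|^2+|w|^2/4=1$. Fix $j$ and a point where $w\neq 0$ and
$|v|\ge1/2$. Let $v_i$, $w_i$ be the components of $\p_jv$, $\p_jw$ in the
oriented orthonormal frame with first vector $w/|w|$ and third vector $v/|v|$.
Differentiating the two constraints gives $|v|w_3=-|w|v_1$ and
$|v|v_3=-|w|w_1/4$. Hence
\[
 |\det(w,\p_jv,\p_jw)|=\frac{|w|^2}{|v|}\Bigl|v_1v_2-\frac{w_1w_2}4\Bigr|
 \le\frac{|w|^2}{4|v|}\bigl(|\p_ju|^2+|\p_jU|^2\bigr).
\]
Where $|v|<1/2$ we have $|w|>1$, and the determinant is at most
$\frac12|w|^2(|\p_ju|^2+|\p_jU|^2)$.
\end{proof}

Let $u$ and $U$ have bounded stereographic coordinates $z$ and $Z$. Then
$|u-U|\sim|z-Z|$, $|\nabla u|\le2|\nabla z|$ and $|R|\le2|\cR(Z)|$, so that
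\begin{equation}\label{l2z}
 \frac d{dt}\|u-U\|_2\le(1+C\|z-Z\|_\infty^2)
 \bigl(\|\nabla z\|_\infty^2+\|\nabla Z\|_\infty^2\bigr)\|u-U\|_2+2\|\cR(Z)\|_2 .
\end{equation}
For nearby maps the growth factor is thus $e^{\Lambda}$.

In the rest of this section time intervals lie in $[0,T]$, and all functions
satisfy $\|z(t)\|_2+\|z(t)\|_\infty\le B$. Implicit constants may depend on $B$
and $T$. In the next lemma it matters that $C_0$ does not depend on $k$.

\begin{lemma}\label{hk}
Let $z$ be an $H^\infty$ solution with $\|\nabla^jz\|_\infty\lesssim\Xi^j$ for
$j=1,2,3$, where $\Xi\ge1$. There is $C_0=C_0(d)$ such that for odd $k\ge5$
\[
 \|z(t)\|_{H^k}\lesssim_k e^{C_0\Lambda(z;t_0,t)}\bigl(\|z(t_0)\|_{H^k}+\Xi^{3k}\bigr).
\]
\end{lemma}

\begin{proof}
A \emph{remainder of weight $n$} is a sum of terms
$c(z)\prod_i\p^{\gamma_i}z$, conjugates allowed, with $c$ smooth,
$1\le|\gamma_i|\le k-1$ and $\sum|\gamma_i|=n$. For $n=k$ or $k+2$ and any
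$\epsilon>0$, its $L^2$ norm is at most
\begin{equation}\label{rem}
 C\,\Xi^{3}\bigl(\|\nabla^{k-1}z\|_2+\Xi^{k-1}\|z\|_2\bigr)
 \le\epsilon\|\nabla^kz\|_2+C_\epsilon\Xi^{3k}.
\end{equation}
To see the first bound, rescale to $\Xi=1$. The factors of order at most $3$ are
bounded. The others are derivatives of $\nabla^3z$ of total order at most $k-4$,
and the Gagliardo--Nirenberg inequalities apply.

Write $k=2l+1$ and $\psi=(\psi_1,\dots,\psi_d)$. Then $\Delta_D^l\psi$ equals
$(1+|z|^2)^{-1}\Delta^l\nabla z$ plus a remainder of weight $k$. Hence
$y=\|\Delta_D^l\psi\|_2+\Xi^{3k}$ is comparable to $\|z\|_{H^k}+\Xi^{3k}$. By
\eqref{mse},
\[
 (D_0-i\Delta_D)\Delta_D^l\psi_j=-\Delta_D^l(F_{jn}\psi_n)
 +\sum_{i=0}^{l-1}\Delta_D^i\,[D_0,\Delta_D]\,\Delta_D^{l-1-i}\psi_j .
\]
Here $[D_0,\Delta_D]=2\sqrt{-1}\,F_{0n}D_n+\sqrt{-1}\,(\p_nF_{0n})$. Since
$D_n\psi_0=D_0\psi_n$, \eqref{mse} shows that $\p_nF_{0n}$ equals
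$4\Re(\overline{\Delta_D\psi_n}\,\psi_n)$ plus terms involving at most two
derivatives of $z$.

Expand the right hand side by the Leibniz rule. A factor with $k$ derivatives of
$z$ arises only if $\Delta_D^l$ falls on one factor of $F_{jn}\psi_n$, or if, in the
last summand, $\Delta_D^{l-1}$ falls on $\Delta_D\psi_n$. These terms are bounded
by $C(d)|\psi|^2|\Delta_D^l\psi|$. All others form a remainder of weight $k+2$.
Since $\Delta_D$ is symmetric, \eqref{rem} gives
$y'\le(C(d)\|\nabla z\|_\infty^2+C_k)y$.
\end{proof}

\begin{lemma}\label{tail}
Let $z$ be an $H^\infty$ solution on $[t_0,t_0+t']$ with $\|z\|_{H^k}\le N$,
$k\ge2$. Let $R\ge\max\{1,t'\}$, and suppose that $z(t_0)$ vanishes for
$|x|\ge R/2$. Then
\[
 \|z(t)\|_{L^2(|x|\ge R)}\lesssim_k N(t'/R)^{k-1}.
\]
\end{lemma}

\begin{proof}
Let $R/2=R_0<\dots<R_J=R$ be equally spaced, and let $y_j$ be the supremum in $t$
of $\|z\|_{L^2(|x|\ge R_j)}$. We test the identity
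\[
 \p_t\frac{|z|^2}{1+|z|^2}=-2\nabla\cdot\frac{\Im(\bar z\nabla z)}{(1+|z|^2)^2}
\]
with $\chi^2$, where $\chi=1$ for $|x|\ge R_{j+1}$ and $\chi=0$ for
$|x|\le(R_j+R_{j+1})/2$. By interpolation,
$\|\nabla z\|_{L^2(\operatorname{supp}\chi)}\lesssim y_j^{1-1/k}N^{1/k}$. Hence
$y_{j+1}\lesssim(t'/R)\,y_j^{1-1/k}N^{1/k}$. As $y_0\le N$, we get
$y_J\lesssim N(t'/R)^{k(1-(1-1/k)^J)}$. Choose $J=J(k)$ large.
\end{proof}

We now pass from approximate to exact solutions.

\begin{lemma}\label{stab}
Fix $m\ge d+3$ and $Q\ge1$. Let $\Xi$ be large, in terms of $m$, $Q$ and the
implicit constants, and let $0<\zeta\le\Xi^{-12m}$. Let $f\in H^\infty$, and let
$Z:[t_0,t']\to H^\infty$ be $C^1$ except for at most two jumps. Assume, for
$j=1,2,3$ and all $k$,
\[
 \|\nabla^jZ\|_\infty\lesssim\Xi^j,\qquad e^{\Lambda(Z;t_0,t')}\le\zeta^{-Q},\qquad
 \|f\|_{H^k}+\|Z\|_{H^k}\lesssim_k\zeta^{-Q}\Xi^{3k}.
\]
Assume also that
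\begin{align*}
 \cE:={}&e^{\Lambda(Z;t_0,t')}\|f-Z(t_0)\|_2
 +\int_{t_0}^{t'}e^{\Lambda(Z;t,t')}\|\cR(Z)\|_2\,dt\\
 &+\sum_te^{\Lambda(Z;t,t')}\|Z(t+)-Z(t-)\|_2\ \le\ \zeta .
\end{align*}
Then the solution $z$ with $z(t_0)=f$ exists on $[t_0,t']$, and
\[
 \|z-Z\|_2\lesssim\cE,\qquad \|z-Z\|_{H^m}\le\zeta^{1/4},\qquad
 \Lambda(z;t_0,t')\le\Lambda(Z;t_0,t')+1 .
\]
\end{lemma}

\begin{proof}
Suppose that $\|z-Z\|_{H^m}\le\Xi^{-2}$ up to some time. Up to that time the
bound for $\Lambda(z)$ holds, and the rate in \eqref{l2z} is at most
$2\|\nabla Z\|_\infty^2+1$. This gives the $L^2$ bound. Lemma \ref{hk} gives
$\|z\|_{H^k}\lesssim_k\zeta^{-(C_0+1)Q}\Xi^{3k}$. We interpolate, with $k$ large
in terms of $m$ and $Q$:
\[
 \|z-Z\|_{H^m}\lesssim\zeta^{1-\frac mk(1+(C_0+1)Q)}\,\Xi^{3m}
 \le\zeta^{3/4}\,\Xi^{3m}\le\zeta^{1/2}.
\]
The same interpolation applies at $t_0$ and just after each jump. A continuity
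argument and the continuation criterion complete the proof.
\end{proof}

\section{The induction}\label{ind}

Fix $0<\delta<1-\alpha$ and $\sigma>0$ with
\begin{equation}\label{ds}
 100\sigma\le\min\{\delta,1-\delta\},\qquad
 s+\frac{\sigma d}2<1+\delta\Bigl(\frac d2-1\Bigr).
\end{equation}
To each integer $m\ge d+3$ we attach $K(m)\ge12m+C(d)$, with $C(d)$ large. We then
attach $b(m)$, so large that $\sigma b\ge2(K+d+2)$ and that \eqref{mu} below
holds. Both are increasing in $m$. Let
$B=1+\sup_t(\|z^*\|_2+\|z^*\|_\infty)$.

At stage $n$ we have an integer $m_n$, numbers
$\lambda_n,\lambda_{n+1},\kappa_n,\eta_n,\Lambda_n$, and two $H^\infty$ solutions
$z_n^\vt$ on $[0,T]$, $\vt\in\{0,1\}$. With $K=K(m_n)$ and $b=b(m_n)$, they satisfy
the following conditions.
\begin{enumerate}
\item[(H1)] $\lambda_n^b\le\lambda_{n+1}\le\lambda_n^{2b}$,
$\ 1\le\kappa_n\le\lambda_n$ and $\eta_n=\lambda_{n+1}^{-K}$.
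\item[(H2)] $z_n^\vt(0)=f_n+\vt\eta_n\cos(\kappa_nx_2)\,\p_1f_n$. The function $f_n$
is supported in $|x|\le\lambda_n$, and
$|\p^\gamma f_n|\le C_\gamma\lambda_n^{|\gamma|}$ with $C_\gamma$ independent of
$n$ and $m_n$.
\item[(H3)] $\|\nabla^jz_n^\vt\|_\infty\le\lambda_n^j$ for $j=1,2,3$.
\item[(H4)] $\Lambda(z_n^\vt;0,T)\le\Lambda_n$ and
$\eta_ne^{\Lambda_n}\le\lambda_n^{d+1}$.
\end{enumerate}
Condition (H4) says that the initial difference, amplified at the maximal rate,
is only a fixed power of $\lambda_n$.

\begin{proposition}\label{step}
There are $c>0$ and numbers $\lambda_*(m)$ with the following property. Suppose
that (H1)--(H4) hold at stage $n$, that
$\|z_n^\vt\|_2+\|z_n^\vt\|_\infty\le B$, and that $\lambda_n\ge\lambda_*(m_n)$.
Let $m_{n+1}\in\{m_n,m_n+1\}$. Then (H1)--(H4) can be satisfied at stage $n+1$
with
\[
 z_{n+1}^\vt=z_n^\vt+P^\vt+\varrho^\vt .
\]
With $\lambda=\lambda_{n+1}$, the function $P^\vt(t)$ vanishes on
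$|x|\le\lambda^{2\sigma}$ if $t=0$ or $t\ge\lambda^{-\delta/2}$, and
\begin{gather}
 \|P^\vt\|_{H^s\cap C^\alpha}+\|\varrho^\vt\|_{H^{m_n}}\le\lambda^{-c},\qquad
 \|\nabla P^\vt(t)\|_\infty\le\frac{(\log\lambda)^2\lambda^\delta}{1+\lambda^{2\delta}t},
 \label{inc}\\
 \|\varrho^\vt(T)\|_2\le\lambda^{-\sigma/2}\eta_ne^{\Lambda_n}.\label{incT}
\end{gather}
\end{proposition}

The proof occupies the next three sections. We write $m=m_n$, $f=f_n$,
$K'=K(m_{n+1})$, $b'=b(m_{n+1})$, and
\begin{gather*}
 \lambda=\lambda_{n+1},\qquad \nu=\lambda^\delta,\qquad \varepsilon=\nu/\lambda,\qquad
 \Omega=\lambda^\sigma,\qquad \ell=\Omega^2,\\
 \mu=\lambda_n^3,\qquad G=K'b'\log\lambda,\qquad \kappa=\kappa_{n+1}=\nu\sqrt G .
\end{gather*}
Implicit constants may depend on $m$. Exponents denoted by $C$ depend only on $d$
and $m$ in powers of $\mu$, and only on $d$ in powers of $\lambda$. Since
$\mu\le\lambda^{3/b}$, taking $b$ and then $\lambda_*$ large gives
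\begin{equation}\label{mu}
 \mu^C\le\Omega^{1/10},\qquad \varepsilon,\ \nu^{-1},\ \lambda^{-1/2}\le\Omega^{-100},
 \qquad G\le(\log\lambda)^2\le\lambda_n^{1/10}.
\end{equation}
The new packet crosses the support of $f$ between the times $t_1$ and $t_2$,
defined by
\begin{equation}\label{t1}
 1+\nu^2t_1=\kappa/\kappa_n,\qquad t_2=t_1+2\ell/\lambda .
\end{equation}
Note that $1/(\nu\mu)\le t_1\le t_2\le\mu/\nu$.

\section{Amplification in a wave packet}

Let $\beta_1=\beta_2=1$ and $\beta_j=G^{-2}$ for $j\ge3$. We use the variables
\[
 \tau=\nu^2t,\quad S=\frac\tau{1+\tau},\quad
 y=x-\bigl(2\lambda(t-t_1)-2\ell\bigr)e_1,\quad Y_j=\frac{\nu y_j}{1+\beta_j\tau},
\]
and write $\tau_i$, $S_i$ for the values at $t_i$. The phase
\[
 \varphi=\lambda x_1-\lambda^2t+\sum_{j=1}^d\frac{\beta_j\nu^2y_j^2}{4(1+\beta_j\tau)}
\]
solves $\p_t\varphi+|\nabla\varphi|^2=0$. Put
\[
 h=(1+G^{-2}\tau)^{2-d},\qquad g=\prod_j(1+\beta_j\tau)^{-1}=(1+\tau)^{-2}h .
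\]
A \emph{packet} is a function $P=\varepsilon g^{1/2}e^{i\varphi}W(S,Y)$ with $W$
supported in the cube $|Y|_\infty\le1.1\,\Omega$. By \eqref{mu} and \eqref{t1} it
is supported in $|y|\lesssim\Omega\mu$ for $t\le t_2$. It vanishes on
$|x|\le\ell$ for $t\le t_1$ and for $t\ge t_2$. Direct computation gives
\begin{equation}\label{gradP}
 \nabla P=\nu g^{1/2}e^{i\varphi}(iWe_1+\varepsilon\cD W),\qquad
 \cD_j=\frac{i\beta_jY_j}2+\frac{\p_{Y_j}}{1+\beta_j\tau},
\end{equation}
and $\cR(P)=\varepsilon g^{1/2}e^{i\varphi}\cF(W)\,dS/dt$, where
\[
 \cF(W)=i\p_SW+\sum_{j=1}^d\Bigl(\frac{1+\tau}{1+\beta_j\tau}\Bigr)^2\p_{Y_j}^2W
 -\frac{2h\overline W(iWe_1+\varepsilon\cD W)^2}{1+\varepsilon^2g|W|^2}.
\]
The coefficients of the second derivatives are at most $G^4$. The last term,
including its sign, is $2h|W|^2W$ plus terms with a factor $\varepsilon$. Also
$\|\cR(P)\|_2\,dt=\varepsilon\nu^{-d/2}\|\cF(W)\|_2\,dS$.

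Let $\chi(\xi)=\prod_j\chi_0(\xi_j)$, where $0\le\chi_0\le1$ is smooth, equals $1$
on $[-1,1]$ and is supported in $[-1.1,1.1]$. Set
\[
 A=\sqrt{G/2}\;\chi(Y/\Omega),\qquad \Theta=2A^2\int_0^Sh\,dS' .
\]
Let $(p,q)(S,Y)$ solve
\begin{equation}\label{pq}
 \p_Sp=Gq,\qquad \p_Sq=G\bigl(2h\chi(Y/\Omega)^2-1\bigr)p,\qquad (p,q)|_{S=0}=(0,1).
\end{equation}

\begin{lemma}\label{amp}
There are functions $W$ and $V$ on $0\le S\le S_1$, supported in the cube, with
$W(0)=A$ and $V(0)=\cos(\sqrt GY_2)(iA+\varepsilon\cD_1A)$, such that $\cF(W)$ and
$e^{-GS}d\cF(W)V$ are negligible. With cost $G$ for $Y$ derivatives,
\begin{align*}
 W&=e^{i\Theta}\bigl(A+O(\Omega^{-1})\bigr),\\
 V&=e^{i\Theta}\bigl(A(p+iq)\cos(\sqrt GY_2)+O(\mu^C\Omega^{-1}e^{GS})\bigr).
\end{align*}
Moreover $|p+iq|\le e^{GS}$. For $|Y_2|,\dots,|Y_d|\le\Omega$ the integral
$J=\int A^2p(S_1,Y)\,dY_1$ is a constant with
\begin{equation}\label{J}
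 \tfrac13G\Omega e^G\le J\le2G\Omega e^G .
\end{equation}
\end{lemma}

\begin{proof}
In this proof a $Y$ derivative costs $\mu/\Omega$. Then $A=O(\sqrt G)$,
$e^{i\Theta}=O(1)$ and $Y=O(\Omega)$. For $W=e^{i\Theta}(A+w)$ the equation
$\cF(W)=0$ reads
\[
 i\p_Sw+2hA^2(w+\bar w)=\cN(w),\qquad w(0)=0 .
\]
Here $\cN(w)$ consists of the terms of degree two and three in $w$, the second
derivatives of $W$, and the terms with a factor $\varepsilon$. On the class
$w=O(\Omega^{-1})$ it is $O(\mu^C\Omega^{-2})$, with Lipschitz constant
$\mu^C\Omega^{-1}$. The left hand side is inverted by integrating first for
$\Re w$ and then for $\Im w$, with the loss of a factor $G$. So Lemma
\ref{picard} applies, and the iteration preserves the support.

Next let $V=e^{i\Theta}(V_1\cos\sqrt GY_2+V_2\sin\sqrt GY_2)$. The equation
$d\cF(W)V=0$ holds if
\[
 i\p_SV_j-GV_j+2hA^2(V_j+\overline V_j)=\cN_j(V_1,V_2),\qquad j=1,2,
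\]
where the $\cN_j$ are real linear differential operators which gain a factor
$\mu^C\Omega^{-1}$. For $V_j=p+iq$ the left hand side gives the system
\eqref{pq}. The symmetric part of its matrix has norm $Gh\chi^2\le G$. Thus its
propagator from $S'$ to $S$ has norm at most $e^{G(S-S')}$. By Duhamel's formula
each $Y$ derivative of the propagator costs $G/\Omega$. We apply Lemma
\ref{picard} to $e^{-GS}(V_1,V_2)$ and obtain $V$ with the stated expansion.

Finally, $1-h\lesssim\min\{1,G^{-2}\tau\}$, and so
$G\int_0^1(1-h)\,dS\lesssim G^{-1}\log G$. Also $G(1-S_1)\le G\mu/\nu$. Where
$\chi=1$, comparison with the system for $h=1$ gives
$p(S_1)=(\frac12+o(1))e^G$. This covers $|Y_1|\le\Omega$. The rest of the support
has length $\Omega/5$ in $Y_1$, and there $|p|\le e^G$. This proves \eqref{J}.
\end{proof}

We define
\begin{equation}\label{eta}
 a=\varepsilon g(\tau_1)^{1/2},\qquad
 \fa=\frac{4\lambda a^2\sqrt G}{\kappa_n}Je^{-G},\qquad
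 \eta=\eta_{n+1}=\frac{\eta_ne^{-G}}{\fa}.
\end{equation}
From $(1+\tau_1)^{-d}\le g(\tau_1)\le(1+\tau_1)^{-2}$, \eqref{t1} and \eqref{J} we
obtain
\begin{equation}\label{att}
 a\lambda\le\mu,\qquad \lambda^{-d}\le\fa\le1,\qquad
 \lambda\eta e^G\le\lambda^{d+1}\eta_n .
\end{equation}
For $0\le t\le t_1$ let
\[
 P^\vt=\varepsilon g^{1/2}e^{i\varphi}(W+\vt\lambda\eta V).
\]
By \eqref{gradP} and the choice of $V(0)$,
\begin{equation}\label{shear}
 P^\vt(0)=P^0(0)+\vt\eta\cos(\kappa x_2)\,\p_1P^0(0).
\end{equation}
Lemma \ref{amp}, \eqref{gradP} and \eqref{att} give
\begin{equation}\label{rate}
 2\|\nabla P^\vt\|_\infty^2\,dt\le(G+1)\,dS .
\end{equation}
So the bound of Lemma \ref{l2} agrees with the actual growth $e^{GS}$ of $V$. By
Taylor's formula, up to a negligible error,
\begin{equation}\label{resI}
 \|\cR(P^\vt)\|_2\,dt\lesssim\lambda^C(\eta e^{GS})^2\,dS .
\end{equation}

\section{The packet crosses the map}

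In this section derivatives cost $\mu$, and $f=O(1)$.

We first approximate $z_n^\vt$ on the short interval $[0,t_2]$. Apply Lemma
\ref{picard} to \eqref{sm} with $\mathcal P=\p_t$. Each iteration gains a factor
$t_2\mu^C$. We obtain approximate solutions $F^\vt$ with $F^\vt(0)=z_n^\vt(0)$,
supported in $|x|\le\lambda_n$, such that
\begin{equation}\label{F}
 F^0=f+O(\Omega^{-90}),\qquad
 F^1-F^0=\eta_n\bigl(\cos(\kappa_nx_2)\p_1f+O(\Omega^{-90})\bigr).
\end{equation}
By Lemma \ref{stab}, $z_n^\vt-F^\vt$ is negligible in $H^m$ on $[0,t_2]$.

On $[t_1,t_2]$ we use the time $r=\lambda(t-t_1)\in[0,2\ell]$. We look for a
solution $Z(r,x,\varphi)$, where $Z(r,x,\theta)$ is $2\pi$-periodic in $\theta$:
\begin{equation}\label{ansatz}
 Z=Z_0+a\widetilde Z,\qquad
 \widetilde Z=Z_1e^{i\theta}+\tfrac12a\Gamma(Z_0)Z_1^2e^{2i\theta}+\lambda^{-3/2}Z_\perp .
\end{equation}
The functions $Z_0$ and $Z_1$ do not depend on $\theta$, and the Fourier modes $0$
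and $1$ of $Z_\perp$ vanish. We show in the appendix that \eqref{sm} follows from
\begin{align}
 \p_rZ_0&=\frac i\lambda\bigl(\Delta Z_0-\Gamma(Z_0)(\nabla Z_0)^2\bigr)
 +a^2\Bigl(\frac{4|Z_1|^2\p_1Z_0}{(1+|Z_0|^2)^2}+\Omega^{-90}N_0\Bigr),\label{e0}\\
 (\p_r+2\p_1)Z_1&=2\Gamma(Z_0)(\p_1Z_0)Z_1+\Omega^{-90}N_1,\label{e1}\\
 Z_\perp&=\Omega^{-90}N_\perp .\label{e2}
\end{align}
The $N_j$ are smooth functions of $(Z_0,Z_1,Z_\perp)$ which are local in $(r,x)$.
They and their first two differentials are $O(1)$ if $Z_0,Z_\perp=O(1)$ and
$Z_1=O(\mu)$.

Let $W^{\rm in}(x)$ and $V^{\rm in}(x)$ be the functions of Lemma \ref{amp} at
$t=t_1$. They are $O(\sqrt G)$ and $O(\sqrt Ge^G)$, because the factor relating
$\p_{x_j}$ to $\p_{Y_j}$ is at most $\kappa_nG^2$. By \eqref{t1},
\begin{equation}\label{match}
 \sqrt G\,Y_2=\kappa_nx_2\quad\text{at }t=t_1 .
\end{equation}
We seek $Z_0$ supported in $|x|\le\lambda_n$, $Z_1$ supported in the initial cube
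translated by $2re_1$, and $Z_\perp$ supported in the intersection of these sets.
The equations respect these conditions, see the appendix. The intersection is
empty near $t_1$ and $t_2$.

\begin{lemma}\label{cross}
Up to negligible errors, the system \eqref{e0}--\eqref{e2} has a solution with
these supports and
\[
 Z_0|_{t_2}=F^0(t_2),\quad Z_1|_{t_1}=W^{\rm in},\quad
 Z_0=f+O(\Omega^{-90}),\quad Z_1=O(\sqrt G),\quad Z_\perp=O(1).
\]
Its linearization has, up to negligible errors, a solution
$(\dot Z_0,\dot Z_1,\dot Z_\perp)=O(\mu e^G)$ with the same supports,
$\dot Z_0|_{t_1}=0$, $\dot Z_1|_{t_1}=V^{\rm in}$ and
\begin{equation}\label{kick}
 \lambda\eta\,\dot Z_0|_{t_2}
 =\eta_n\bigl(\cos(\kappa_nx_2)\p_1f+O(\mu^C\Omega^{-1})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=\int_{-\infty}^{x_1}\Gamma(f)\p_1f\,dx_1'$. Then
$|e^\Phi|=1+|f|^2$, and $e^{\pm\Phi}=O(1)$ by (H2) and the choice
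$\mu=\lambda_n^3$. The operator
\[
 \p_r+2\p_1-2\Gamma(f)\p_1f=e^\Phi(\p_r+2\p_1)e^{-\Phi}
\]
is inverted from $r=0$ with the loss of a factor $\ell=\Omega^2$. We invert
$\p_r$ in \eqref{e0} from $r=2\ell$, with the same loss. For the unknowns
$(\Omega^{40}(Z_0-f),Z_1,Z_\perp)$ each iteration gains at least $\Omega^{-30}$, by
\eqref{mu} and $a\le\mu/\lambda$. Lemma \ref{picard} gives the solution. The
equations and \eqref{F} then yield $Z_0=f+O(\Omega^{-90})$ and
\[
 Z_1=e^\Phi\,W^{\rm in}(x-2re_1)+O(\Omega^{-80}).
\]

For the linearized system we integrate both equations from $r=0$, and use the
unknowns $e^{-G}(a^{-2}\Omega^{-10}\dot Z_0,\dot Z_1,\dot Z_\perp)$. Each iteration
gains at least $\Omega^{-7}$, so Lemma \ref{picard} applies again. Inserting the
resulting bounds into the equations gives
\[
 \dot Z_1=e^\Phi\,V^{\rm in}(x-2re_1)+O(\Omega^{-80}e^G).
\]
The factor $|e^\Phi|^2$ cancels the denominator in \eqref{e0}, and therefore
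\[
 \dot Z_0|_{t_2}=a^2\Bigl(8\,\p_1f\int_0^{2\ell}
 \Re\bigl(\overline{W^{\rm in}}V^{\rm in}\bigr)(x-2re_1)\,dr+O(\Omega^{-70}e^G)\Bigr).
\]
For $|x|\le\lambda_n$ the segment of integration crosses the whole packet, and on
it $|Y_j|\le\mu\le\Omega$ for $j\ge2$. Moreover
$|dr|=\sqrt G\,|dY_1|/(2\kappa_n)$. By Lemma \ref{amp} and \eqref{match} the
integral equals
\[
 \frac{\sqrt G}{2\kappa_n}\bigl(J\cos(\kappa_nx_2)+O(\mu^Ce^G)\bigr).
\]
Now \eqref{kick} follows from \eqref{J} and \eqref{eta}.
\end{proof}

On $[t_1,t_2]$ we insert
$(Z_0,Z_1,Z_\perp)+\vt\lambda\eta(\dot Z_0,\dot Z_1,\dot Z_\perp)$ into
\eqref{ansatz} and put $\theta=\varphi$. We write the result as $Z_0^\vt+P^\vt$,
where $Z_0^\vt=Z_0+\vt\lambda\eta\dot Z_0$. This continues the packet $P^\vt$
without a jump. By \eqref{att},
\begin{equation}\label{resII}
 \|\cR(Z_0^\vt+P^\vt)\|_2\lesssim\lambda^C\eta_n^2 .
\end{equation}
By \eqref{F} and \eqref{kick},
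\begin{equation}\label{out}
 \|Z_0^\vt(t_2)-z_n^\vt(t_2)\|_2\lesssim\mu^C\Omega^{-1}\eta_n .
\end{equation}
The functions $Z_0^0$ and $Z_0^1$ agree at $t_1$. After the crossing they differ
by the shear required in (H2) at stage $n$.

It remains to extend both parts in time. We continue $Z_0$ backward to $[0,t_1]$
as an approximate solution of \eqref{sm}, in the same way as $F^\vt$ was
constructed. It is still $f+O(\Omega^{-90})$.

At time $t_2$ the function $P^\vt$ is a packet whose profile is $O(\sqrt G)$, with
cost $\mu^2$ for $Y$ derivatives. The remaining interval in $S$ has length
$1-S_2\le\mu/\nu$. So Lemma \ref{picard} with $\mathcal P=\p_S$ solves $\cF=0$ on
it up to a negligible error, with the same bounds. This defines $P^\vt$ on
$[t_2,T]$, and $\Lambda(P^\vt;t_2,T)\lesssim G(1-S_2)\le1$.

On the whole interval $[0,T]$ we now have
\begin{equation}\label{Pb}
 |\p_x^\gamma P^\vt|\lesssim_\gamma\sqrt G\,\varepsilon g^{1/2}\lambda^{|\gamma|},
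 \qquad |\operatorname{supp}P^\vt(t)|\lesssim\Omega^d\nu^{-d}g^{-1}.
\end{equation}

\section{The difference of two solutions}

\begin{proof}[Proof of Proposition \ref{step}]
\emph{The new data.} Let $\phi_\lambda=\lambda^d\phi(\lambda\,\cdot)$, where
$\hat\phi\in C_0^\infty$ equals $1$ near the origin, and put
\[
 f'=\chi(x/\lambda_n)\,\phi_\lambda*Z_0(0),\qquad f_{n+1}=f'+P^0(0).
\]
The difference $f'-Z_0(0)$ is negligible with all derivatives, since
$\mu\le\lambda^{1/2}$. The bounds in (H2) hold for $f_{n+1}$ with constants
depending only on $B$, $\chi$ and $\phi$. Its support lies in
$|x|\lesssim\lambda t_1+\ell$, and hence in $|x|\le\lambda$. We define
$z_{n+1}^\vt(0)$ by (H2).

\emph{Before the crossing.} Let $z_-^\vt$ be the solution with datum
$f'+\vt\eta\cos(\kappa x_2)\p_1f'$. We apply Lemma \ref{stab} on $[0,t_1]$ with
$Z=Z_0$, $\Xi=\lambda$ and $\zeta=\lambda^{-12m}$. It gives
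\begin{equation}\label{minus}
 \|z_-^\vt-Z_0\|_2\lesssim\lambda\eta,\qquad
 \|z_-^\vt-Z_0\|_{H^m}\le\lambda^{-3m}.
\end{equation}
Lemma \ref{hk} with $\Xi=\mu$ now yields
$\|z_-^\vt\|_{H^k}\lesssim_k\mu^{d+1}\kappa^k$. Since $\kappa t_1\le\mu$, Lemma
\ref{tail} gives
\[
 \|z_-^\vt\|_{L^2(|x|\ge\ell/2)}\lesssim_k\mu^{d+1}\kappa\,(\mu/\ell)^{k-1},
\]
which is negligible. By interpolation, $z_-^\vt$ is negligible in
$H^1\cap W^{1,\infty}$ on $|x|\ge\ell$.

\emph{After the crossing.} Let $z_+^\vt$ be the solution with
$z_+^\vt(t_2)=Z_0^\vt(t_2)$. We apply Lemma \ref{stab} on $[t_2,T]$ with
$Z=z_n^\vt$, $\Xi=\mu$ and $\zeta=\Omega^{-1/3}$. By \eqref{out} and (H4),
\[
 \cE\lesssim\mu^C\Omega^{-1}\eta_ne^{\Lambda_n}\le\Omega^{-1/2}.
\]
The other hypotheses follow from \eqref{mu}, Lemma \ref{hk} and
$e^{\Lambda_n}\le\lambda^{K+1}$. Hence $z_+^\vt$ exists up to time $T$,
$\Lambda(z_+^\vt;t_2,T)\le\Lambda_n+1$, and
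\begin{equation}\label{plus}
 \|z_+^\vt-z_n^\vt\|_2\lesssim\mu^C\Omega^{-1}\eta_ne^{\Lambda_n},\qquad
 \|z_+^\vt-z_n^\vt\|_{H^m}\le\Omega^{-1/12}.
\end{equation}
By Lemmas \ref{hk} and \ref{tail},
\[
 \|z_+^\vt\|_{L^2(|x|\ge\ell/2)}\lesssim_k\lambda^{C_0(K+1)}\mu^{3k+d}\ell^{1-k}.
\]
As $C_0$ does not depend on $k$, this is negligible. So $z_+^\vt$ too is negligible
in $H^1\cap W^{1,\infty}$ on $|x|\ge\ell$.

\emph{The exact solutions.} Define
\[
 Z^\vt=P^\vt+\begin{cases}z_-^\vt,&0\le t<t_1,\\ Z_0^\vt,&t_1\le t\le t_2,\\
 z_+^\vt,&t_2<t\le T.\end{cases}
\]
By \eqref{shear}, $Z^\vt(0)=z_{n+1}^\vt(0)$. Outside $[t_1,t_2]$ the packet is
supported where $z_\pm^\vt$ is negligible. So there $\cR(Z^\vt)-\cR(P^\vt)$ is
negligible. On $[0,t_2]$ the second summand has gradient at most $C\mu$, and on
$[t_1,t_2]$ the packet has gradient at most $\mu^2$. These contribute at most $1$
to $\Lambda$. With \eqref{rate} we obtain
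\[
 \Lambda(Z^\vt;t,T)\le\Lambda_n+C+\begin{cases}G(1-S),&t<t_1,\\0,&t\ge t_1.\end{cases}
\]
The only jump is at $t_1$. By \eqref{minus} it has size at most
$C\lambda\eta\le\eta_n^2$.

We apply Lemma \ref{stab} on $[0,T]$ with $\Xi=\lambda$ and
$\zeta=\lambda^{-12m}$. The factor $e^{G+\Lambda_n}$ is a fixed power of $\lambda$,
so negligible errors remain negligible. Since
\[
 \int_0^1e^{G(1-S)}(\eta e^{GS})^2\,dS\le(\eta e^G)^2\le\lambda^{2d}\eta_n^2,
\]
the estimates \eqref{resI} and \eqref{resII} give
\begin{equation}\label{E}
 \cE\lesssim\lambda^C\eta_n^2e^{\Lambda_n}=\lambda^{C-K}\eta_ne^{\Lambda_n}.
\end{equation}
By (H4) and the choice of $K$ this is less than $\zeta$. Thus $z_{n+1}^\vt$ exists
on $[0,T]$. It differs from $Z^\vt$ by at most $C\cE$ in $L^2$, and by at most
$\lambda^{-3m}$ in $H^m$.

\emph{The inductive conditions.} Condition (H3) follows from \eqref{Pb}. We may
take $\Lambda_{n+1}=\Lambda_n+G+C$. Then \eqref{eta} and \eqref{att} give
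\[
 \eta_{n+1}e^{\Lambda_{n+1}}=e^C\fa^{-1}\eta_ne^{\Lambda_n}
 \le e^C\lambda^d\lambda_n^{d+1}\le\lambda^{d+1},
\]
which is (H4). We define
$\lambda_{n+2}=\eta_{n+1}^{-1/K'}=\lambda^{b'}(\lambda^K\fa)^{1/K'}$. This number
lies between $\lambda^{b'}$ and $\lambda^{b'+1}$, so (H1) holds.

Finally put $\varrho^\vt=z_{n+1}^\vt-z_n^\vt-P^\vt$. On $[0,t_2]$ the functions
$z_n^\vt$, $z_-^\vt$ and $Z_0^\vt$ are all within $\Omega^{-80}$ of $f$ in $H^m$.
On $[t_2,T]$ we use \eqref{plus}. This gives the bound for $\varrho^\vt$ in
\eqref{inc}, and \eqref{incT} follows from \eqref{plus} and \eqref{E}. By
\eqref{Pb},
\[
 \|P^\vt\|_{H^s}\lesssim\sqrt G\,\lambda^{s-1-\delta(d/2-1)+\sigma d/2},\qquad
 \|P^\vt\|_{C^\alpha}\lesssim\sqrt G\,\lambda^{\alpha+\delta-1},
\]
and $\|\nabla P^\vt\|_\infty\lesssim\sqrt G\,\nu/(1+\nu^2t)$. Both exponents of
$\lambda$ are negative, by \eqref{ds} and $\delta<1-\alpha$. This completes the
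proof of \eqref{inc}. The statement on the support holds because
$t_2\le\lambda^{-\delta/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m_0=d+3$, $K_0=K(m_0)$, $f_0=z^*(0)$ and $\kappa_0=1$. Take $\lambda_0$ large,
$\lambda_1=\lambda_0^{b(m_0)}$ and $\eta_0=\lambda_1^{-K_0}$. Then $z_0^0=z^*$, and
$z_0^1$ exists by Lemma \ref{stab}. Conditions (H1)--(H4) hold with $\Lambda_0$
independent of $\lambda_0$.

We apply Proposition \ref{step} repeatedly. We choose $m_{n+1}=m_n+1$ if
$\lambda_{n+1}\ge\lambda_*(m_n+1)$, and $m_{n+1}=m_n$ otherwise. Then
$m_n\to\infty$. By \eqref{inc} the increments are summable in
$C([0,T];H^s\cap C^\alpha)$, and their sum tends to zero as
$\lambda_0\to\infty$. So the bound $B$ persists, and the limits
$z^\vt=\lim z_n^\vt$ lie in the given neighborhood of $z^*$. This proves (c).

For $1<p<2$ the gradient of the $n$-th packet has $L^pL^\infty$ norm at most
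$C_p(\log\lambda_n)^2\lambda_n^{\delta(1-2/p)}$, which is summable. On a compact
subset of $(0,T]\times\R^d$, or of $\{0\}\times\R^d$, only finitely many packets
are nonzero. The terms $\varrho^\vt$ are summable in every $H^m$. Hence the data
are smooth, and the $z^\vt$ are classical solutions for $t>0$, smooth in $x$. By
the equation they are smooth in $t$ as well. This proves (b).

The data agree, since
$\|z_n^1(0)-z_n^0(0)\|_\infty\lesssim\eta_n\lambda_n\to0$. It remains to separate
the solutions at time $T$. Let $\mathcal B$ be the ball
$|x|\le\lambda_1^{2\sigma}$. The function $\cos(x_2)\p_1f_0$ is not zero, so
\eqref{l2z}, used backward in time, gives
$\|z_0^1(T)-z_0^0(T)\|_2\gtrsim\eta_0$. By Lemmas \ref{hk} and \ref{tail} the part
of this norm outside $\mathcal B$ is $o(\eta_0)$ as $\lambda_0\to\infty$.

All packets vanish on $\mathcal B$ at time $T$. By \eqref{incT}, (H4) and
$\sigma b\ge2(K+d+2)$,
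\begin{align*}
 \|z^\vt(T)-z_0^\vt(T)\|_{L^2(\mathcal B)}
 &\le\lambda_1^{-\sigma/2}\eta_0e^{\Lambda_0}
 +\sum_{n\ge1}\lambda_{n+1}^{-\sigma/2}\lambda_n^{d+1}\\
 &\le o(\eta_0)+\sum_{n\ge1}\lambda_n^{-K_0-1}=o(\eta_0).
\end{align*}
Therefore $z^0(T)\ne z^1(T)$ if $\lambda_0$ is large.
\end{proof}

\appendix
\section{Appendix}

Here we derive \eqref{e0}--\eqref{e2}. Let $\omega=\nabla\varphi/\lambda$. For
$t_1\le t\le t_2$ and $|x|\lesssim\ell$, both $\omega-e_1$ and
$\Delta\varphi/\lambda$ are $O(\ell\varepsilon\mu)=O(\Omega^{-97})$. By the eikonal
equation, $Z(r,x,\varphi)$ solves \eqref{sm} if
\begin{multline}\label{prof}
 \lambda^2|\omega|^2(\p_\theta^2-i\p_\theta)Z+i\lambda\p_rZ
 +2\lambda\omega\cdot\nabla Z_\theta+(\Delta\varphi)Z_\theta+\Delta Z\\
 =a^2\lambda^2|\omega|^2\,\Gamma(Z)\widetilde Z_\theta^2
 +2a\lambda\,\Gamma(Z)\widetilde Z_\theta\,\omega\cdot\nabla Z+\Gamma(Z)(\nabla Z)^2 .
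\end{multline}
The operator $\p_\theta^2-i\p_\theta$ multiplies $e^{ij\theta}$ by $j-j^2$. It
annihilates the modes $0$ and $1$, and has a bounded inverse on the others.

We expand the right hand side in $a$, using $a\le\mu/\lambda$ and
$\p_{\bar z}\Gamma=2(1+|z|^2)^{-2}$. With coefficients $c_j=O(\mu^C)$ which do not
depend on $\theta$,
\begin{align*}
 \Gamma(Z)\widetilde Z_\theta^2
 &=-\Gamma(Z_0)Z_1^2e^{2i\theta}+a(c_1e^{i\theta}+c_3e^{3i\theta})
 +O(\mu^C\lambda^{-3/2}),\\
 \Gamma(Z)\widetilde Z_\theta\,\omega\cdot\nabla Z
 &=\Gamma(Z_0)(\omega\cdot\nabla Z_0)\widetilde Z_\theta
 +a\Bigl(\frac{2i|Z_1|^2\,\omega\cdot\nabla Z_0}{(1+|Z_0|^2)^2}+c_2e^{2i\theta}\Bigr)
 +O(a\mu^C\lambda^{-1}),\\
 \Gamma(Z)(\nabla Z)^2&=\Gamma(Z_0)(\nabla Z_0)^2+a\mathcal L\widetilde Z+O(a^2\mu^C).
\end{align*}
Here $\mathcal L$ is a real linear first order operator in $x$, with coefficients
$O(\mu^C)$ which do not depend on $\theta$.

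The functions $\widetilde Z_\theta$ and $\mathcal L\widetilde Z$ have mean zero in
$\theta$. So the mean of \eqref{prof} is
\[
 i\lambda\p_rZ_0+\Delta Z_0=\Gamma(Z_0)(\nabla Z_0)^2
 +a^2\lambda\Bigl(\frac{4i|Z_1|^2\,\omega\cdot\nabla Z_0}{(1+|Z_0|^2)^2}
 +O(\mu^C\lambda^{-1/2})\Bigr).
\]
The first mode of \eqref{prof}, divided by $ia\lambda$, is
\[
 \Bigl(\p_r+2\omega\cdot\nabla+\frac{\Delta\varphi}\lambda\Bigr)Z_1
 =2\Gamma(Z_0)(\omega\cdot\nabla Z_0)Z_1+O(\mu^C\lambda^{-1}).
\]
In the remaining modes, the term
$-a^2\lambda^2|\omega|^2\Gamma(Z_0)Z_1^2e^{2i\theta}$ occurs on both sides and
cancels. After division by $a$ we are left with
\[
 \lambda^{1/2}|\omega|^2(\p_\theta^2-i\p_\theta)Z_\perp=O(\mu^C).
\]
Replacing $\omega$ by $e_1$ and using \eqref{mu}, we arrive at
\eqref{e0}--\eqref{e2}. All the error terms are Taylor remainders of smooth
functions of the unknowns and their derivatives. Their differentials therefore
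obey the same bounds.

On an open set where $Z_1=Z_\perp=0$, the function $Z$ does not depend on
$\theta$, so $N_1=N_\perp=0$. On an open set where $Z_0=Z_\perp=0$, every term of
\eqref{prof} is a multiple of $e^{i\theta}$, so $N_0=N_\perp=0$. This gives the
support properties used in Lemma \ref{cross}.

\end{document}
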